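\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,mathtools,esint,geometry,hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\NN}{\mathcal N}
\newcommand{\KK}{\mathbf K}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Var}{Var}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}
\title{Riemannian surfaces with prescribed Laplace spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Inverse spectral problem, Neumann Laplacian, discrete spectrum, multiplicity}

\begin{abstract}
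We ask which sequences $0=\lambda_0<\lambda_1\le\lambda_2\le\dots\to\infty$ occur as the entire spectrum, with multiplicities, of the Neumann Laplacian of a Riemannian manifold of dimension at least two. It is necessary that, for some $C$ and all large $k$, the interval $[k,k+C]$ contains at least $k$ of the numbers $\sqrt{\lambda_n}$. We prove that this condition becomes sufficient when $C$ is replaced by a fixed negative power of $\log k$. The sequence is then realized by a smooth, connected, negatively curved surface of finite area, which need not be complete.
\end{abstract}
\maketitle

\section{Introduction}

One of the basic tasks of inverse spectral theory is to describe the sequences that are spectra of Laplacians; see \cite[Section~1.1]{Z04}. For finitely many eigenvalues the answer is due to Y.~Colin de Verdi\`ere \cite{CdV87}: on a closed manifold of dimension at least three, every list $0<\lambda_1\le\dots\le\lambda_N$ begins the nonzero spectrum of some metric. J.~Lohkamp \cite{L96} added control of volume and curvature. Recent variants include the Dirichlet problem \cite{HW} and an approximate version in constant negative curvature \cite{M26}. Singular geometries leave more room. R.~Hempel, L.~Seco and B.~Simon \cite{HSS91} prescribed the essential spectrum of the Neumann Laplacian of a bounded domain, and R.~Hempel, T.~Kriecherbauer and P.~Plankensteiner \cite{HKP97} prescribed in addition a bounded part of the discrete spectrum.

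In these theorems the eigenvalues above some level are left free. The difficulty at high energy is that every ball, however small, creates infinitely many modes of its own. To prescribe the whole spectrum one has to move all of them to given positions by changes made outside the ball.

\subsection{The problem and the main result}

Let $\mathcal M$ be a smooth connected Riemannian manifold, not necessarily compact or complete. Its Neumann Laplacian is the operator of the form $\int|\nabla u|^2$ on $\{u\in L^2:\nabla u\in L^2\}$. This covers closed manifolds and Euclidean domains. We are given a sequence
\begin{equation}\label{seq}
0=\lambda_0<\lambda_1\le\lambda_2\le\dots,\qquad \lambda_n\to\infty,
\end{equation}
and we say that $\mathcal M$ \emph{realizes} it if the Neumann Laplacian has compact resolvent and exactly these eigenvalues, counted with multiplicity. Put
$$\NN(a,b)=\#\{n:\ a\le\sqrt{\lambda_n}\le b\}.$$
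A standard quasimode argument, recalled in Appendix~\ref{app:nec}, gives the following restriction.

\begin{proposition}\label{prop:nec}
If \eqref{seq} is realized by a manifold of dimension at least two, then there is $C>0$ such that
\begin{equation}\label{nec}
\NN(k,k+C)\ge k\quad\text{for all large }k.
\end{equation}
\end{proposition}

Our main result says that, up to a logarithmic factor, there is no other restriction.

\begin{theorem}\label{th:main}
Assume that the sequence \eqref{seq} satisfies
\begin{equation}\label{suf}
\NN\bigl(k,k+(\log k)^{-500}\bigr)\ge k\quad\text{for all large }k.
\end{equation}
Then it is realized by a smooth, connected, oriented surface of finite area and negative curvature.
\end{theorem}

No separation of the eigenvalues is assumed, and no upper bound on the counting function or on the multiplicities. Gaps of size $\sqrt\lambda\,(\log\lambda)^{-501}$ are allowed, whereas \eqref{nec} forces gaps $O(\sqrt\lambda)$. The exponent $500$ has not been optimized, and we do not know whether \eqref{nec} itself is sufficient. The surface is assembled from infinitely many surfaces of genus two; we neither prescribe its topology nor assert that it is complete.

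\subsection{Outline of the construction}

We work with closed surfaces to which point masses are attached. Tuning weakly coupled resonators exactly and then passing to a norm resolvent limit is a technique of \cite{HKP97}; see \cite{BK22} for its use with $\delta$-interactions. To keep multiple eigenvalues we use transversality as in \cite{CdV87,CdV88}.
\medskip

\noindent\textbf{1) Coupled operator.} For each frequency $j$ we choose about $j(\log j)^{10}$ small sets on the surface which detect all modes of frequency near $j$. A chain of masses carries the signal from each set to very light masses. Among these, couplings of either sign can be imitated by positive conductances. The couplings split every mode into three, located at points of our choice. The high spectrum thus falls into separated clusters, which a contraction argument makes exact.
\medskip

\noindent\textbf{2) Missing eigenvalues.} A term of \eqref{seq} that is not yet an eigenvalue is produced by dividing one mass in two.
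\medskip

\noindent\textbf{3) Passage to a surface.} Finitely many masses are replaced by surfaces, and their conductances by necks. This creates new high-frequency modes, to which the first step is applied again. For this to be possible, the modes must be detectable with bounds that are uniform in the accuracy of the replacement. Repeating the procedure gives the surface of Theorem~\ref{th:main}.

\subsection{Some consequences}

Call a sequence \emph{realizable} if some manifold of dimension at least two realizes it.

\begin{corollary}
\begin{enumerate}
\item[(i)] The sequence $(\lambda_n^\alpha)$ is realizable for every $\alpha\in(0,1)$ if and only if, for every $\eps>0$, one has $\NN(k,k+k^\eps)\ge k^{1-\eps}$ for all large $k$.
\item[(ii)] Let $a>0$, $b\ge0$. The sequence consisting of $0$ and of the numbers $n^a$, $n\ge1$, with multiplicities $\lceil n^b\rceil$ is realizable if $a<2$ and $b>a-1$. It is not realizable if $a>2$ or $b<a-1$.
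\item[(iii)] Every flat torus of dimension $d\ge3$ is isospectral to a connected surface of finite area.
\end{enumerate}
\end{corollary}

\begin{proof}
Under $k\mapsto k^\alpha$, an interval of bounded length $w$ at $k^\alpha$ comes from an interval of length comparable to $wk^{1-\alpha}$ at $k$. So \eqref{nec}, with $\alpha$ close to $1$, gives the condition in (i). Conversely, that condition with small $\eps$ gives \eqref{suf} for $(\lambda_n^\alpha)$. In (ii) the distinct frequencies near $k$ have spacing comparable to $k^{1-2/a}$ and multiplicity comparable to $k^{2b/a}$. For (iii) use the classical fact that the lattice point remainder for an ellipsoid is $O(k^{d-1-\theta})$ with some $\theta>0$.
\end{proof}

\subsection{Organization of the paper}

Section~\ref{sec:ports} introduces networks and the sets that detect modes. The chains are studied in Section~\ref{sec:chain}, and the coupled operator in Section~\ref{sec:co}. Missing eigenvalues are added in Section~\ref{sec:exact}. In Section~\ref{sec:real} masses are replaced by surfaces, and Section~\ref{sec:limit} finishes the proof. Appendix~\ref{app} contains three auxiliary facts.

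Throughout, $L=L_j=\log j$, and $j_0$ is a large absolute constant. In Sections~\ref{sec:ports}--\ref{sec:co} the constants in $\lesssim$ are absolute. Operators, bases and isometries are real unless complex parameters are mentioned. We write $P[u]$ for the quadratic form of $P$, and $|D|$ and $u_D$ for the measure of $D$ and the mean of $u$ over $D$.

\section{Networks and ports}\label{sec:ports}

\subsection{Networks and their convergence}

A \emph{network} consists of a closed surface $M$, possibly empty, a countable set $V$ of \emph{nodes} with summable masses $m_v>0$, and a symmetric kernel $\kappa\ge0$ on the measure space $X=M\sqcup V$. Its operator in $L^2(X)$ is given by the form
$$\int_M|\nabla u|^2+\frac12\iint_{X\times X}\kappa(x,y)|u(x)-u(y)|^2 .$$
We speak of a \emph{link} where $\kappa>0$. The \emph{conductance} between nodes $v,w$ is $c_{vw}=\kappa(v,w)m_vm_w$. A network $F$ is \emph{finite} if $V$ is finite and $\kappa$ is bounded. Its operator $H_F$ is then a bounded perturbation of $-\Delta_M\oplus0$.

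Let $P_\nu,P$ be uniformly semibounded operators with compact resolvent, acting in closed subspaces of one Hilbert space. We write $P_\nu\to P$ if their resolvents $R_\nu,R$ at a large negative number, extended by zero, converge in norm. Suppose that $Y_\nu$ are uniformly bounded and, after extension by zero, $\langle Y_\nu f,g\rangle\to\langle Yf,g\rangle$ for $f,g$ in the space of $P$. Then $R_\nu^{1/2}Y_\nu R_\nu^{1/2}\to R^{1/2}YR^{1/2}$ in norm by compactness, and hence
\begin{equation}\label{bdd}
P_\nu+Y_\nu\to P+Y .
\end{equation}
We also use the formula
\begin{equation}\label{sup}
\langle(P+\mu)^{-1}f,f\rangle=\sup_u\bigl(2\Re\langle f,u\rangle-P[u]-\mu\|u\|^2\bigr),\qquad P+\mu>0 .
\end{equation}

\subsection{Ports}

Let $P$ be a semibounded operator with compact resolvent in $L^2(X)$. For integers $k\ge1$ put
$$q_k[u]=\langle(|P-k^2|+k)u,u\rangle .$$
Note that $k\|u\|^2\le q_k[u]$ and $q_1\lesssim kq_k$. The \emph{ports of level $j$} are sets $D_1,\dots,D_m\subset M$ with weights $w_p>0$. Repetitions and $m=0$ are allowed. They define
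$$B_ju=(\sqrt{w_p}\,u_{D_p})_p\in\C^m,\qquad S_j[u]=\sum_pw_p\fint_{D_p}|u|^2,\qquad \Var_j[u]=S_j[u]-\|B_ju\|^2 .$$
Let $J\ge4j_0$ be a power of two.

\begin{hypothesis}\label{hyp:ports}
Ports are given for all $j\ge J$, and
\begin{enumerate}
\item[(P1)] $m\le2jL^{10}$, $|D_p|>j^{-41}$ and $\sum_pw_p<L^4$;
\item[(P2)] $S_j\le20\,q_k/\min(j,k)$ for all $k\ge1$;
\item[(P3)] $\sum_{J'\le j<2J'}\Var_j\le3q_1/J'$ for every power of two $J'\ge J$;
\item[(P4)] $\|u\|\le L^2\|B_ju\|$ if $u\in\ran\one_{[\lambda-jL^{-2},\lambda+jL^{-2}]}(P)$ with $|\sqrt\lambda-j|\le1$.
\end{enumerate}
On each dyadic range of levels, \textup{(P2)--(P4)} remain true when their right sides are multiplied by some number less than one.
\end{hypothesis}

By (P1),
\begin{equation}\label{crude}
S_j[u]\le j^{42}\|u\|^2 ,
\end{equation}
so (P2) is automatic for $k\ge j^{44}$. It follows that \emph{on finitely many dyadic ranges the hypothesis persists under $P_\nu\to P$}, also if the sets $D_p$ and their measures are changed slightly. Indeed, (P2) and (P3) bound the norms of finitely many convergent operators. Unit vectors violating (P4) would converge, along a subsequence, to a vector violating its strict version for $P$.

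We find ports by weighted random sampling, as in least squares approximation \cite{CM17}. The matrix Chernoff inequality \cite[Theorem~1.1]{T12} has the following consequence. Let $W$ be a sum of independent positive semidefinite $N\times N$ matrices of norm at most $R$, and let $\mu_-\le\mathbb EW\le\mu_+$. Then
\begin{equation}\label{chern}
\mathbb P(\lambda_{\max}(W)\ge s)\le N2^{-s/R}\quad(s\ge6\mu_+),\qquad
\mathbb P(\lambda_{\min}(W)\le\mu_-/2)\le Ne^{-\mu_-/(8R)} .
\end{equation}

\begin{lemma}\label{lem:sample}
Let $J'\ge j_0$ be a power of two. Suppose that for each $j\in[J',2J')$ there is a finite nonempty family of disjoint sets $D\subset M$, with numbers $\omega_D\ge1$, such that
\begin{enumerate}
\item[(G1)] $|D|>j^{-41}$ and $\Omega_*:=\sum_D|D|\omega_D<L^4$;
\item[(G2)] $\fint_D|u|^2\le\omega_Dq_k[u]$ for all $k\ge1$;
\item[(G3)] $\sum_D\int_D|u-u_D|^2\le j^{-4}q_1[u]$;
\item[(G4)] $\|u\|^2\le L^3\sum_D|D||u_D|^2$ for all $u$ as in \textup{(P4)};
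\item[(G5)] $P$ has at most $j^{101}$ eigenvalues below $j^{100}$.
\end{enumerate}
Then ports satisfying Hypothesis~\ref{hyp:ports} on this range can be chosen among these sets.
\end{lemma}

\begin{proof}
For each $j$ draw $m=\lceil jL^{10}\rceil$ sets independently. The set $D$ is drawn with probability $|D|\omega_D/\Omega_*$ and receives the weight $\Omega_*/(m\omega_D)$. Then (P1) holds, $\mathbb ES_j\le q_k/k$, and each summand of $S_j$ is at most $q_k/(jL^6)$.

Apply \eqref{chern} on the spectral subspace below $j^{100}$, with the scalar product $q_k$ and $s=6/\min(j,k)$, for each $k<j^{44}$. On the complementary subspace $S_j\le j^{-2}q_k$ by \eqref{crude}. This gives (P2) with $12$ in place of $20$.

The sum in (P3) has expectation at most $J'^{-3}q_1$ by (G3). The same argument with $s=1/J'$ gives (P3) with $2$ in place of $3$.

On each subspace in (P4) we have $q_j[u]\lesssim j\|u\|^2$. So \eqref{chern} applies to $\|B_ju\|^2$ with $\mu_-=L^{-3}$ and $R\lesssim L^{-6}$. By (G5) only polynomially many such subspaces occur. Altogether the probability of failure is at most $J'^Ce^{-c(\log J')^3}<1$.
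\end{proof}

\section{The chain operator $A$}\label{sec:chain}

In this section and the next we assume Hypothesis~\ref{hyp:ports}. To each port of level $j$ we attach a chain of length $r=25$. Put $g=g_j=jL^{-3}$. Let $K_j$ be the tridiagonal $r\times r$ matrix with $j^2$ on the diagonal and $-g$ next to it, acting on $y=(y_1,\dots,y_r)\in(\C^m)^r$. Define
$$\mathfrak c_j[u,y]=g^2(K_j^{-1})_{11}S_j[u]-2g\Re\langle B_ju,y_1\rangle+K_j[y].$$
After completing the square, this form has the shape
\begin{equation}\label{shape}
\begin{gathered}
Q_j[u]+\KK_j[y-\Phi_ju],\qquad \KK_j\ge j^2/6,\\
\|\Phi_ju\|^2\lesssim j^{-2}S_j[u],\qquad 0\le Q_j[u]\lesssim\Var_j[u]+j^{-2}\|u\|^2 .
\end{gathered}
\end{equation}

\begin{lemma}\label{lem:tail}
The sum of $P$ and of forms \eqref{shape}, $j\ge J$, is closed and has compact resolvent. The sums over $J\le j<J'$ converge to it as $J'\to\infty$, at a rate depending only on a lower bound for $P$.
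\end{lemma}

\begin{proof}
By (P2) with $k=1$ and (P3), $\sum_{j\ge J'}(Q_j[u]+\|\Phi_ju\|^2)\lesssim q_1[u]/J'$. Closedness and compactness follow on passing to the variables $u$ and $y^{(j)}-\Phi_ju$. The components $j\ge J'$ of a vector of form norm one have norm $O(J'^{-1/2})$. Conversely, a vector for the truncated form can be extended by $y^{(j)}=\Phi_ju$ at relative cost $O(1/J')$. Now use \eqref{sup}.
\end{proof}

Fix a bounded self-adjoint operator $Y_0$ in $L^2(X)$, and let $A$ be the operator of $P+Y_0+\sum_{j\ge J}\mathfrak c_j$. Let $E_j$ embed $\C^m$ as the last component $y_r$ of level $j$; we call its coordinates the \emph{ends}. The next lemma shows that the ends detect every mode of frequency near $j$.

\begin{lemma}\label{lem:obs}
If $j\ge J$ and $|\sqrt\lambda-j|\le2/3$, then for all $\psi$ in the domain of $A$
$$\|\psi\|\lesssim L^{79}\bigl(\|E_j^*\psi\|+j^{-1}\|(A-Y_0-\lambda)\psi\|\bigr).$$
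\end{lemma}

\begin{proof}
Write $\psi=(u,(y^{(i)}))$ and $(A-Y_0-\lambda)\psi=(f,(f^{(i)}))$. Let $\sigma$ be the quantity in parentheses above. We solve the equations of level $j$ backwards, starting from $y_r^{(j)}$. Each of the $25$ steps costs a factor $O(j/g)=O(L^3)$, so
\begin{equation}\label{back}
\|y^{(j)}\|+\|B_ju\|\lesssim L^{75}\sigma .
\end{equation}
For $i\ne j$ one has $\|(K_i-\lambda)^{-1}\|\lesssim|i^2-j^2|^{-1}$. Eliminating these $y^{(i)}$, we obtain for every test function $v$
\begin{equation}\label{elim}
(P-\lambda+T)[u,v]=\langle f,v\rangle+g_j\langle y_1^{(j)},B_jv\rangle+\sum_{i\ne j}g_i\bigl\langle((K_i-\lambda)^{-1}f^{(i)})_1,B_iv\bigr\rangle,
\end{equation}
where
$$T[u]=\sum_ig_i^2(K_i^{-1})_{11}S_i[u]-\sum_{i\ne j}g_i^2((K_i-\lambda)^{-1})_{11}\|B_iu\|^2 .$$

We claim that $|T[u]|\lesssim L^{-5}q_j[u]$. By \eqref{crude} the levels $i\le j^{1/100}$ contribute $O(j^{-1/2})q_j$. By (P2) the levels $j^{1/100}<i\le2j$ contribute at most a constant times
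$$L^{-6}\Bigl(\frac1j+\sum_{i\le2j,\ i\ne j}\frac1{\min(i,j)}\Bigl(1+\frac{i^2}{|i^2-j^2|}\Bigr)\Bigr)q_j\lesssim L^{-5}q_j .$$
For $i>2j$ the resolvent identity bounds the two terms together by $CL^{-6}(\Var_i+j^2i^{-2}S_i)$. By (P2) and (P3) these sum to $O(L^{-6})q_j$. This proves the claim.

Next, note that
\begin{equation}\label{sum}
\sum_{i\ne j}\frac{i^2}{(i^2-j^2)^2\min(i,j)}\lesssim\frac1j .
\end{equation}
By (P2), \eqref{back} and \eqref{sum}, the right side of \eqref{elim} is $O(j^{1/2}L^{75}\sigma\,q_j[v]^{1/2})$. Write $u=u'+u''$, where $u'$ is the projection to the subspace in (P4). Testing with $v=\operatorname{sgn}(P-\lambda)u''$ gives
$$q_j[u'']^{1/2}\lesssim L^2\bigl(L^{-5}q_j[u]^{1/2}+j^{1/2}L^{75}\sigma\bigr).$$
By (P4) and (P2), $q_j[u']^{1/2}\lesssim L^2(j^{1/2}\|B_ju\|+q_j[u'']^{1/2})$. Adding these bounds and absorbing the term $L^{-1}q_j[u]^{1/2}$, we get $q_j[u]\lesssim jL^{158}\sigma^2$. This controls $\|u\|$. Finally, \eqref{sum} gives $\sum_{i\ne j}\|y^{(i)}\|^2\lesssim q_j[u]/j+\sigma^2$.
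\end{proof}

\section{The coupled operator $H(Z)$ and its spectrum}\label{sec:co}

Here we extend $A$ to an operator $A^\circ$ whose high spectrum lies on a fixed discrete set. We then imitate $A^\circ$ by a network and estimate the error.

\subsection{The model operator $A^\circ$}

For $j\ge j_0$ divide $\Delta_j=[(j-\frac12)^2,(j+\frac12)^2)$ into $\lceil L^{82}\rceil$ equal \emph{blocks}. Divide each block into $\lceil L^{318}\rceil$ equal \emph{slots}, of length
$$\ell=\ell_j\asymp jL^{-400}.$$
The endpoints of the slots are called \emph{grid points}. The four points dividing a slot into five equal parts are its \emph{anchors}. For an anchor $t\in\Delta_j$ put $\ell_t=\ell_j$.

Keeping the anchors fixed, move the endpoints of slots and blocks by at most $\ell/100$, so that none is an eigenvalue of $A$. For a block $\Omega$ let $\Omega^+$ be its union with its two neighbours. We assume that for every block of level $j\ge J$
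\begin{equation}\label{obs}
\|\psi\|<L^{80}\|E_j^*\psi\|,\qquad 0\ne\psi\in\ran\one_{\Omega^+}(A).
\end{equation}
By Lemma~\ref{lem:obs} this holds automatically once $j$ exceeds a number depending only on $\|Y_0\|$.

Let $I$ be a slot of level $j\ge J$. Let $t_1$ be the first anchor of its left neighbour, $t_2$ its own second anchor, and $t_3$ the third anchor of its right neighbour. There are continuous functions $\alpha_s\gtrsim1$ near $I$ with
$$\sum_{s=1}^3\alpha_s(\lambda)^2=1,\qquad\sum_{s=1}^3\alpha_s(\lambda)^2t_s=\lambda .$$
Embed $\mathcal E_I=\ran\one_I(A)$ isometrically in $\mathcal E_I^3$ by $\psi\mapsto(\alpha_s(A)\psi)_s$, and let $\mathcal H_I$ be the orthogonal complement. In this decomposition
$$t_1\oplus t_2\oplus t_3=\begin{pmatrix}A|_{\mathcal E_I}&b_I\\ b_I^*&D_I\end{pmatrix},\qquad\|b_I\|+\|D_I-t_2\|\lesssim\ell .$$
Let $\mathcal H_\Omega,b_\Omega,D_\Omega$ be the direct sums over the slots of a block $\Omega$. If $\mathcal H_\Omega\neq0$, add one more unit vector $o_\Omega$. Assign to it the fourth anchor $\tau_\Omega$ of a slot of level $\lfloor j/2\rfloor$, using different slots for different blocks. Thus $\tau_\Omega\sim j^2/4$.

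The operator $A^\circ$ equals $t_1\oplus t_2\oplus t_3$ on each $\mathcal E_I^3$, equals $\tau_\Omega$ on $o_\Omega$, and equals $A$ on the spectral subspace below the slots of level $J$. For an anchor $t$ in use, let $\iota_t$ be an isometry of $\C^{N_t}$ onto the summand assigned to $t$. By \eqref{obs} and (P1), $N_t\le2jL^{10}$ for $t\in\Delta_j$.

Our parameters are families $Z=(Z_t)$ of complex symmetric $N_t\times N_t$ matrices with
$$\|Z\|:=\sup_t\|Z_t\|/\ell_t\le\delta ,$$
where $\delta$ is a small absolute constant. For a slot $I$, regard $Z_{t_s}$ as an operator on $\mathcal E_I$ and write $\alpha_s=\alpha_s(A)$. Put $W_{ss}=\alpha_sZ_{t_s}\alpha_s$ and $W_{12}=W_{21}=\frac12(W_{33}-W_{11}-W_{22})$, and similarly for the other pairs. The rows of $(W_{ss'})$ sum to zero. Hence $(\alpha_s^{-1}W_{ss'}\alpha_{s'}^{-1})$ annihilates the embedded space $\mathcal E_I$ and is an operator on $\mathcal H_I$.

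Together with $Z_{\tau_\Omega}$ on $o_\Omega$, these operators define $X_\Omega$ on $\mathcal H_\Omega\oplus\C o_\Omega$. Their direct sum $X(Z)$ is linear in $Z$, and
\begin{equation}\label{X}
\iota_t^*X(Z)\iota_t=Z_t,\qquad\|X_\Omega\|\lesssim\delta\ell .
\end{equation}

\subsection{Hubs}

The coupling $b_\Omega$ is nonlocal and has entries of both signs. That positive networks can produce responses of either sign at a nonzero frequency is known from \cite{MS08}. We need a version with very few extra nodes.

Let $\Omega$ have level $j$ and $N=\dim\ran\one_\Omega(A)>0$. By \eqref{obs}, $N\le m$, and $\one_{\Omega^+}(A)E_j$ maps $\C^m$ onto $\ran\one_{\Omega^+}(A)$. Let $R_\Omega$ be its Moore--Penrose right inverse, and put $G_\Omega=R_\Omega b_\Omega$. Then
\begin{equation}\label{G}
\one_{\Omega^+}(A)E_jG_\Omega=b_\Omega,\qquad\|G_\Omega\|\lesssim\ell L^{80}.
\end{equation}

The \emph{hub} of $\Omega$ has $n=2N+1$ nodes. Identify $o_\Omega$ with $n^{-1/2}(1,\dots,1)\in\C^n$, and $\mathcal H_\Omega$ with its orthogonal complement. Choose the latter identification so that all entries of $G_\Omega$ have modulus less than $\frac12\ell L^{81}n^{-1/2}$. This is possible: for a random isometry, concentration on the sphere and a union bound give entries $O(\|G_\Omega\|(L/n)^{1/2})$ with positive probability. Put
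$$e=m^{-1/2}(1,\dots,1)\in\C^m,\qquad\beta_j=\ell L^{81}m^{1/2}\lesssim j^{3/2}L^{-314}.$$

Let $\KK_j$ be the symmetric matrix which equals $K_j$ on the chains of level $j$, equals $D_\Omega\oplus\tau_\Omega$ on each hub, and couples that hub to the ends by $G_\Omega-\beta_je\,o_\Omega^*$. The entries of this coupling are less than $-\frac12\beta_j(mn)^{-1/2}$. If $\lambda_\Omega$ is the centre of $\Omega$, the off-diagonal entries within the hub equal
$$-(\lambda_\Omega-\tau_\Omega)/n+O(jL^{-82})\le-cjL^{-10}.$$
All couplings between hubs and ends together have norm at most $j^{3/2}$. So $\KK_j\ge j^2/5$, and its off-diagonal entries are nonpositive.

Let $h$ solve $\KK_jh=\xi$, where $\xi$ equals $(g\sqrt{w_p})_p$ on the first nodes of the chains and vanishes elsewhere. Every node is connected to a first node, so $h>0$. Also $\|h\|\lesssim L^2/j$. Write $h_1,h_r,h_\Omega$ for the components of $h$ on first nodes, ends and hubs. We have $\|h_\Omega\|\lesssim\beta_jj^{-2}\|h_r\|$.

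To insert $Z$ without changing $h$, add to $\KK_j$ for each hub the form
\begin{equation}\label{control}
\sum_p\frac{h_{r,p}^2}{\|h_r\|^2}\,X_\Omega\Bigl[y_\Omega-\frac{y_{r,p}}{h_{r,p}}h_\Omega\Bigr].
\end{equation}
Its matrix annihilates $h$ and has no entries between different ends. It differs from $X_\Omega$ by $O(\ell\beta_jj^{-2})$ in norm, which is $o(\beta_j(mn)^{-1/2})$. For real $Z$ the resulting matrix $\KK_j(Z)$ therefore has the same off-diagonal sign pattern as $\KK_j$, and $\KK_j(Z)h=\xi$.

Give each node $a$ the mass $h_a^2$ and put $y_a=h_aU_a$. Then
\begin{multline}\label{markov}
\sum_pg\sqrt{w_p}\,h_{1,p}\fint_{D_p}|u|^2-2g\Re\langle B_ju,y_1\rangle+\KK_j(Z)[y]\\
=\sum_pg\sqrt{w_p}\,h_{1,p}\fint_{D_p}|u-U_{1,p}|^2-\sum_{a<b}\KK_j(Z)_{ab}h_ah_b|U_a-U_b|^2 .
\end{multline}
This is a network form, and $Z$ affects only positive conductances between nodes.

Eliminating the hubs changes the block of the ends by $O(j)$, and $(K_j^{-1})_{1r}=O(j^{-26})$. Hence the block of $\KK_j(Z)^{-1}$ on the first nodes is $(K_j^{-1})_{11}+O(j^{-51})$. By (P1), the first term of \eqref{markov} then differs from that of $\mathfrak c_j$ by at most $j^{-2}\|u\|^2$, and \eqref{markov} has the shape \eqref{shape}.

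For a bounded operator $Y$ in $L^2(X)$, let $H(Z)$ be the sum of $P+Y_0+Y$ and the forms \eqref{markov}, $j\ge J$. If $P+Y_0+Y=H_F$ and $Z$ is real, this is the operator of a network. It has the same form domain as $A^\circ$: both forms control $\sum_jj^2\|E_j^*\psi\|^2$ and the corresponding sum over hubs, and the couplings are $O(j^{3/2})$.

\subsection{The high spectrum of $H(Z)$}

\begin{lemma}\label{lem:cluster}
Given $J$ and $\mu$, there is a grid point $\Theta_0=\Theta_0(J,\mu)$ with the following property. Let $\|Y\|<\mu$ and $\|Z\|\le\delta$, both possibly complex, and let $t>\Theta_0$ be an anchor in use. Then the Riesz projection $\Pi$ of $H(Z)$ for the circle $|z-t|=\ell_t/20$ exists, and the matrix
\begin{equation}\label{F}
\mathcal F_t=(\iota_t^*\Pi\iota_t)^{-1/2}\,\iota_t^*(H(Z)-t)\Pi\iota_t\,(\iota_t^*\Pi\iota_t)^{-1/2}
\end{equation}
satisfies $\|\mathcal F_t-Z_t\|\lesssim\delta^2\ell_t$. For self-adjoint data, the spectrum of $H(Z)$ above $\Theta_0$ consists of the eigenvalues of the matrices $t+\mathcal F_t$, with multiplicities.
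\end{lemma}

\begin{proof}
Let $\Re z\in\Delta_j$ with $j\ge2J$, and let $|z-t|\ge\ell_t/20$ for all anchors in use. Define $\varrho$ to be $\ell_j+\dist(\Re z,I)$ on $\mathcal E_I^3$, and $\ell_j+|A^\circ-\Re z|$ on the remaining summands. Then
$$|A^\circ-z|\gtrsim\varrho,\qquad\|\varrho^{-1/2}X(Z)\varrho^{-1/2}\|\lesssim\delta .$$
The space of $A$ reduces $\varrho$, and there $\varrho\gtrsim\ell_j+|A-\Re z|$. Since $\|(A-i^2)E_i\|\le i$, we have $\|\one_{\{|\lambda-i^2|>i^2/20\}}(A)E_i\|\lesssim1/i$. It follows that
\begin{equation}\label{far}
\|\varrho^{-1/2}E_i\|\lesssim1/i\qquad\text{if }|i-j|\ge j/10 .
\end{equation}
We estimate the four parts of $\mathcal R=H(Z)-A^\circ-X(Z)$, each multiplied by $\varrho^{-1/2}$ on both sides. Below, $i$ is the level of $\Omega$.

\emph{(a) The terms $E_iG_\Omega-b_\Omega$ and their adjoints.} At most three blocks lie within half a block length of $\Re z$. For these, \eqref{G} shows that the range lies in a spectral subspace where $\varrho\gtrsim jL^{-82}$. For the other blocks, $\varrho\gtrsim jL^{-82}$ on the hub, and $\varrho\gtrsim|i^2-j^2|$ there if $|i-j|\ge2$. In both cases $\varrho\ge\ell_j$ on the other side.

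The operators $E_iG_\Omega$ of one level have joint norm $O(\ell_iL_i^{80+41})$. Different levels have orthogonal domains and ranges, and so do different $b_\Omega$. The contribution is therefore
$$\lesssim\ell_jL^{121}(\ell_j\,jL^{-82})^{-1/2}\lesssim L^{-38}.$$

\emph{(b) The terms $-\beta_iE_ie\,o_\Omega^*$ and their adjoints.} If $|i-j|<j/10$, then $\varrho\gtrsim j^2$ on $o_\Omega$. By orthogonality these levels contribute $O(j^{3/2}L^{-314+41}j^{-1}\ell_j^{-1/2})=O(L^{-73})$. By \eqref{far}, the squared Hilbert--Schmidt norm of the rest is at most a constant times
$$\sum_\Omega\frac{iL_i^{-628}}{\ell_j+|\tau_\Omega-\Re z|}\lesssim jL^{-628}\frac L{\ell_j}+\sum_{i>4j}\frac{L_i^{-546}}i\lesssim L^{-227}.$$
For $i\le4j$ we used that the $\tau_\Omega$ are distinct anchors.

\emph{(c) The differences between \eqref{control} and $X_\Omega$.} On the ends and hubs of level $i$ these have norm $O(i^{1/2})$. The levels $i\le4j$ contribute $O(j^{1/2}/\ell_j)$. By \eqref{far} the others contribute $O(\sum_{i>4j}i^{-3/2})$.

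\emph{(d) The operator $Y$ and the changes in the first terms of $\mathfrak c_i$.} These contribute at most $(\mu+1)/\ell_j$.

Thus $\|\varrho^{-1/2}\mathcal R\varrho^{-1/2}\|\le\delta^2$ for $\Re z\ge\Theta_0$. The Neumann series shows that $z$ lies in the resolvent set along the whole segment from $A^\circ$ to $H(Z)$. In particular $\operatorname{rank}\Pi=N_t$. On the circle about $t$ the series and \eqref{X} give
$$\iota_t^*(H(Z)-z)^{-1}\iota_t=(t-z)^{-1}-(t-z)^{-2}Z_t+O(\delta^2/\ell_t).$$
Integration yields $\iota_t^*\Pi\iota_t=1+O(\delta^2)$ and the bound for $\mathcal F_t$. In the self-adjoint case, $\mathcal F_t$ is the matrix of $H(Z)-t$ in an orthonormal basis of $\ran\Pi$.
\end{proof}

By \eqref{suf}, after increasing $j_0$, more than $2jL^{10}$ terms of \eqref{seq} lie within $\delta\ell_j/8$ of each anchor $t\in\Delta_j$. Let $t+T_t$ be the diagonal matrix formed by the first $N_t$ of them.

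\begin{proposition}\label{prop:tune}
Let $\Theta\ge\Theta_0(J,\mu)$ be a grid point. Given $Y$ with $\|Y\|<\mu$ and $(Z_t)_{t<\Theta}$ of norm less than $\delta/2$, there is a unique $(Z_t)_{t>\Theta}$ of norm at most $\delta/2$ such that
\begin{equation}\label{tune}
\mathcal F_t=T_t\quad\text{for all }t>\Theta .
\end{equation}
It has norm at most $\delta/4$, depends holomorphically on the data, and is real for real data.
\end{proposition}

\begin{proof}
Here $Y$ is symmetric, possibly complex, so each $\mathcal F_t$ is symmetric. The map $Z\mapsto\mathcal F-Z$ is holomorphic and $O(\delta^2)$ on the ball of radius $\delta$. By Cauchy's estimate its Lipschitz constant on the ball of radius $\delta/2$ is $O(\delta)$. Hence $Z_t\mapsto T_t-(\mathcal F_t-Z_t)$, $t>\Theta$, is a contraction into the ball of radius $\delta/4$.
\end{proof}

\section{Networks with exact spectrum}\label{sec:exact}

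We now describe the objects on which the induction runs. Consider a finite network $F$, a decomposition $H_F=P+Y_0+Y$ with bounded $Y_0,Y$, and levels $j\ge J$ attached to $F$ as in Section~\ref{sec:co}. Thus Hypothesis~\ref{hyp:ports} and \eqref{obs} hold. Fix a real $Z$ with $\|Z\|<\delta/2$ that satisfies \eqref{tune}, where $\Theta\ge\Theta_0(J,\mu)$ for some $\mu>\|Y\|$. Put $H=H(Z)$.

The \emph{low parameters} are the positive conductances between nodes of $F$, whose changes are included in $Y$, and the $Z_t$ with $t<\Theta$. For a small change $p$ of these finitely many parameters, let $\widehat H(p)$ be the operator obtained by solving \eqref{tune} again. We call the network \emph{admissible} if it satisfies the following hypothesis.

\begin{hypothesis}\label{hyp:adm}
\begin{enumerate}
\item[(a)] $M$ is empty, or it is connected, oriented and negatively curved. There are no links within $M$. An open set $U\subset M$ is given, in which every port and the part of $M$ carrying links of $F$ are relatively compact. For large $j$ the ports of level $j$ have diameter at most $j^{-19}$.
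\item[(b)] The eigenvalues of $H$, with multiplicities, form a subsequence of \eqref{seq}. The remaining terms are called \emph{unused}.
\item[(c)] The map which sends $\dot p$ to the restrictions of the form $\widehat H'(0)\dot p$ to the spaces $\ker(H-\lambda)$, $0<\lambda<\Theta$, is onto the direct sum of the spaces of real symmetric forms on them.
\item[(d)] A node $s$ of $F$ is linked only to nodes, and $d(s)=m_s^{-1}\sum_vc_{sv}$ is less than $\Theta$ and less than every unused term.
\end{enumerate}
\end{hypothesis}

A single node, with no ports and no hubs, is admissible. Unused terms always exist, because by \eqref{suf} there are terms very close to every large grid point.

\begin{lemma}\label{lem:raise}
An admissible network stays admissible when $\Theta$ is increased.
\end{lemma}

\begin{proof}
Only (c) needs proof. Let $Z'$ and $\mathcal F'$ collect the matrices between the old and the new threshold. After \eqref{tune} is solved above the new threshold, $\mathcal F'-Z'$ has Lipschitz constant $O(\delta)$ in $Z'$. So $\partial\mathcal F'/\partial Z'$ is invertible. The restrictions in (c) for the newly included eigenvalues are the diagonal blocks of $d\mathcal F'$ with respect to the eigenspaces of the $T_t$, and hence can be prescribed. By uniqueness, the old family is the subfamily on which $\mathcal F'$ is constant. Along it the restrictions for the old eigenvalues can then be corrected at will.
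\end{proof}

\begin{lemma}\label{lem:stab}
Let $H$ be admissible. Let $H_\nu(p,Z)$ be network operators as in Section~\ref{sec:co}, with the same $J,\mu,\Theta$ and the same space of low parameters. Suppose that these enter $Y$ through uniformly bounded linear maps. Assume that each $N_t$ is eventually unchanged, that each $\iota_t$ converges, and that $H_\nu(p,Z^\nu)\to H(p,Z)$ whenever $p$ is small and real and $Z^\nu_t\to Z_t$ for every $t$.

Then there are real $p_\nu\to0$ such that, for large $\nu$, the operator $\widehat H_\nu(p_\nu)$ satisfies \textup{(b)} and \textup{(c)} and has the same eigenvalues below $\Theta$ as $H$. Moreover $\widehat H_\nu(p_\nu)\to H$.
\end{lemma}

\begin{proof}
Fix a real $p$. Any coordinatewise limit of the solutions of \eqref{tune} for $H_\nu$ solves \eqref{tune} for $H$. By uniqueness, $\widehat H_\nu(p)\to\widehat H(p)$.

For each eigenvalue $\lambda\in(0,\Theta)$ of $H$, define $\mathcal F^\nu_\lambda(p)$ as in \eqref{F}, using $\widehat H_\nu(p)$, a small circle about $\lambda$ and an isometry onto $\ker(H-\lambda)$. By Proposition~\ref{prop:tune} and Cauchy's estimate, $\widehat H_\nu(p)-\widehat H_\nu(0)$ is $O(|p|)$ relative to the form norm, uniformly in $\nu$. So the $\mathcal F^\nu_\lambda$ are holomorphic and uniformly bounded on a fixed complex neighbourhood of $0$. By Vitali's theorem they converge together with their derivatives.

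The limit map vanishes at $0$, and by (c) it is a submersion there. Hence $(\mathcal F_\lambda^\nu)_\lambda$ has a real zero $p_\nu\to0$ at which it is a submersion. This gives (c) and all the nonzero eigenvalues below $\Theta$. The one remaining eigenvalue is $0$, since the constants lie in the kernel of a network. The eigenvalues above $\Theta$ are terms of \eqref{seq} with distinct indices by \eqref{tune}.
\end{proof}

\begin{proposition}\label{prop:add}
Let $H$ be admissible, and let $\lambda^{(1)}\le\dots\le\lambda^{(l)}$, $l\ge1$, be its smallest unused terms. For every sufficiently large power of two $J'$ there is an admissible network with first level $J'$ whose operator is arbitrarily close to $H\oplus\lambda^{(1)}\oplus\dots\oplus\lambda^{(l)}$ and has exactly the eigenvalues of this operator.

Its finite part arises from $F$ and the levels $J\le j<J'$ by a small change of conductances, followed by $l$ divisions of a node in two. All its nodes are pairwise linked. Its node $s$ is one part of the last division and may be taken arbitrarily light.
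\end{proposition}

\begin{proof}
\emph{Step 1: enlarging $F$.} Increase $\Theta$ beyond $\lambda^{(l)}$. The forms $\widehat H'(0)\dot p$ vanish on functions that are constant on the set of all nodes. By (c), no eigenfunction with eigenvalue in $(0,\Theta)$ is such a function. For large $J'$, therefore, none is constant on the nodes of the finite network $F'$ made of $F$ and the levels $J\le j<J'$.

Regard $F'$ as the finite part. Extend $P$ by zero on the new nodes, add $\sum_{J\le j<J'}\mathfrak c_j$ to $Y_0$, and put the rest of $H_{F'}$ into $Y$. The operator $H$ is unchanged, and $A$ only acquires a zero direct summand. So Hypothesis~\ref{hyp:ports}, \eqref{obs} and the hubs of the levels $j\ge J'$ are unaffected. The parameters $Z_t$ of the levels below $J'$ have become changes of positive conductances in $F'$. Before making this change of description, use Lemma~\ref{lem:raise} to ensure $\Theta\ge\Theta_0(J',\|Y\|+\lambda^{(l)}+1)$ for the new $Y$. The network is then admissible.

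\emph{Step 2: linking all nodes.} Add a small conductance between every two nodes of $F'$, and restore the spectrum by Lemma~\ref{lem:stab}. The eigenfunctions of Step~1 remain nonconstant on the nodes of $F'$.

\emph{Step 3: dividing $s$.} Let $\lambda=\lambda^{(1)}$. Replace $s$ by nodes $s_1,s_2$ with masses $\pi_1m_s,\pi_2m_s$, where $\pi_1+\pi_2=1$. Put $c_{s_iv}=\pi_ic_{sv}$, and link $s_1$ to $s_2$ with conductance $c>0$. The functions with equal values at $s_1,s_2$ reduce the new operator, and on them it is the old one. Their complement is spanned by the function $\varphi_0$ with values $\pi_2,-\pi_1$ at $s_1,s_2$ and zero elsewhere. Its eigenvalue is
$$d(s)+c/m_{s_1}+c/m_{s_2}.$$
By (d) we can choose $c$ so that this equals $\lambda$. Extend $P$ and $Y_0$ by zero on $\varphi_0$, and $Y$ by $\lambda$. Since $d(s_2)<\lambda$, the node $s_2$ satisfies (d).

It remains to check (c). Variations of the form $\dot c_{s_iv}=\pi_i\dot c_{sv}$ reproduce the old variations on the old eigenspaces. Variation of $c$ controls the entry $(\varphi_0,\varphi_0)$ alone. A variation $\dot c_{s_1v}=-\dot c_{s_2v}=\xi_v$ vanishes on pairs of old vectors, so to first order it does not affect \eqref{tune}. For $\varphi$ in the old eigenspace of $\lambda$, its entry $(\varphi,\varphi_0)$ is $\sum_v\xi_v(\varphi(s)-\varphi(v))$. These functionals span the dual of that eigenspace, because no nonzero $\varphi$ is constant on the nodes. This proves (c).

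The eigenfunctions in question are still nonconstant on the nodes of the finite part. So Step~3 can be repeated for $\lambda^{(2)},\dots,\lambda^{(l)}$.
\end{proof}

\section{From nodes to surfaces}\label{sec:real}

In this section almost all of the finite part is turned into a closed surface. Start from a network given by Proposition~\ref{prop:add}, with $J$ so large that every port of level $j$ has diameter at most $j^{-19}$. Fix $\eps\in(0,\frac12)$.

For each node $v\ne s$ of $F$ take a surface $S_v$ of genus two, constant curvature and area $(1-\eps)m_v$. We call it a \emph{sheet}. Put $S=\bigsqcup S_v$ and $N=M\sqcup S$. Let $F^\eps$ be obtained from $F$ by deleting $s$ and multiplying the masses of nodes, and the conductances between nodes, by $1-\eps$.

\begin{proposition}\label{prop:real}
There are admissible networks with operators $H_\nu$, surfaces $M_\nu$ and open sets $U_\nu$ such that:
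\begin{enumerate}
\item[(i)] $H_\nu\to H$, and the eigenvalues below $\Theta$ are unchanged;
\item[(ii)] $M_\nu$ arises from $N$ by inserting necks, $|M_\nu|\to|N|$, and $-\Delta_{M_\nu}\to H_{F^\eps}$;
\item[(iii)] $M$ is changed only inside a compact set $\Sigma_\nu\subset U$, which is covered by finitely many balls whose radii sum to at most $1/J$, and $U_\nu$ is disjoint from $M\setminus\Sigma_\nu$.
\end{enumerate}
The finite part has the same nodes as $F$, with masses $\eps m_v$ for $v\neq s$.
\end{proposition}

\subsection{Three limits}

The use of many small handles to produce nonlocal terms is known in homogenization theory; see \cite{BKh97} and also \cite{AP25}. We include the argument because we need additional uniform bounds.
\smallskip

\emph{(I) Sheets.} Spread the mass of each $v\ne s$ over $\widetilde S_v=S_v\sqcup\{v\}$. Links between $M$ and $v$ are spread uniformly over $S_v$. Of a conductance $c_{vw}$ with $v,w\ne s$, the part $(1-\eps)c_{vw}$ is spread uniformly over $S_v\times S_w$, and the rest stays between the nodes. The links of $s$ stay as they are.

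Now add the kernel $\Lambda/m_v$ on $\widetilde S_v\times\widetilde S_v$. This adds the operator $\Lambda(1-\mathsf E)$, where $\mathsf E$ averages over each $\widetilde S_v$. It commutes with $-\Delta_N\oplus0$. By \eqref{bdd}, the network converges to $F$ as $\Lambda\to\infty$.
\smallskip

\emph{(II) Circles.} Fix $\Lambda$, and let $\mathfrak k$ be the part of the link form on $N\times N$. Fix a triangulation of $N$ subordinate to isothermal charts, and subdivide it regularly into triangles $a$ of size $\eta$. For each ordered pair with $c_{ab}=\frac12\iint_{a\times b}\kappa>0$, choose coordinate circles $\gamma_{ab}\subset a$ and $\gamma'_{ab}\subset b$ of radii comparable to $\eta$, all disjoint. Replace $\mathfrak k$ by
$$\mathfrak k_\eta[u]=\sum_{a,b}c_{ab}\int_0^1|u(\gamma_{ab}(\theta))-u(\gamma_{ab}'(\theta))|^2\,d\theta .$$
Since $\sum_bc_{ab}\le C|a|$, the trace and Poincar\'e inequalities on the triangles give
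\begin{equation}\label{circ}
\mathfrak k_\eta[u]\le C\|u\|\,\|u\|_{H^1},\qquad\bigl|\mathfrak k_\eta[u]^{1/2}-\mathfrak k[u]^{1/2}\bigr|\le C\eta\|\nabla u\| .
\end{equation}
For the second bound, compare both forms with $\sum c_{ab}|u_a-u_b|^2$. The operators therefore converge as $\eta\to0$.
\smallskip

\emph{(III) Necks.} Fix $\eta$ and a pair of circles $\gamma,\gamma'$ with coefficient $c$. For large $n$ put $\epsilon=n^{-2}e^{-\pi n/c}$. Near $\gamma(l/n)$ and $\gamma'(l/n)$, $1\le l\le n$, use translated isothermal coordinates $z,z'$, in which the metrics are $\rho|dz|^2$ and $\rho'|dz'|^2$. Remove the discs $|z|<\epsilon$ and $|z'|<\epsilon$, glue by $zz'=\epsilon^2$, and use the metric
$$\zeta(|z'|/\sqrt\epsilon)\,\rho\,|dz|^2+\zeta(|z|/\sqrt\epsilon)\,\rho'\,|dz'|^2 .$$
Here $\zeta$ is a smooth cutoff, equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. Do this for all pairs and delete $\mathfrak k_\eta$.

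Negative curvature means that the logarithm of the density is strictly subharmonic, and this property passes to sums. Where a cutoff is not constant, its term is $O(\epsilon)$ in $C^2$ in the coordinate of the other term. So the new surface is negatively curved for large $n$. It is oriented. It is connected, because all nodes are linked and, as $0$ is simple, a nonempty $M$ is linked to one of them.

On $N$ minus the discs, the new metric is conformal and uniformly comparable to the old one. Multiplication by the square root of the density embeds the new $L^2$ space isometrically in $L^2(N)$. Reflection in the circles $|z|=\epsilon$ extends $H^1$ functions to $N$ with uniformly bounded norm. Ports and the remaining links are carried over by restriction.

Let $u_l,u_l'$ be the means of $u$ over $|z|=n^{-2}$ and $|z'|=n^{-2}$. By the choice of $\epsilon$, the energy between these circles is at least $(c/n)|u_l-u_l'|^2$. The squared difference between $u_l$ and the mean of the extension over the $l$th arc of $\gamma$ is at most $C\log n$ times its energy in a disc of radius $C/n$. These discs have bounded overlap. So a sequence with bounded form norm has a subsequence converging in $L^2$, and the lower limit of its energies is at least $\int|\nabla u|^2+\mathfrak k_\eta[u]$.

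Conversely, given a smooth $u$, make it constant on each disc of radius $n^{-2}$ and then harmonic in each neck. The energies converge to the same expression. By \eqref{sup} and the compactness just shown, the resolvents converge in norm as $n\to\infty$.
\smallskip

In all three limits we carry $Y_0$ and $Y$ along by extension by zero and compression, and we subtract them to define $P$. By \eqref{bdd} the operators $P$ converge in each limit.

\subsection{Uniform construction of ports}

We use two known results. On a closed manifold of dimension $d$ with eigenvalues $\mu_l$ and orthonormal eigenfunctions $\varphi_l$, one has uniformly in $x$ \cite{H68}
\begin{equation}\label{weyl}
\sum_{\mu_l\le k^2}|\varphi_l(x)|^2=c_dk^d+O(1+k^{d-1}).
\end{equation}
The second result is due to S.~Dyatlov, L.~Jin and S.~Nonnenmacher \cite[Theorem~2]{DJN22}. If $O$ is a nonempty open subset of a closed, connected, negatively curved surface, then for large $\lambda$ and all $v\in H^2$
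\begin{equation}\label{djn}
\|v\|\le C\|v\|_{L^2(O)}+C\lambda^{-1/2}\log\lambda\,\|(\Delta+\lambda)v\| .
\end{equation}

\begin{lemma}\label{lem:unif}
In each of the limits \textup{(I)--(III)} there is $j_*$, independent of the parameter that is passing to its limit, such that \textup{(G1)--(G5)} hold for $j\ge j_*$. The sets $D$ have diameter at most $j^{-19}$ and are relatively compact in $U\cup S$. For a fixed surface obtained in \textup{(III)} and all large $j$, they may be chosen in any given disc of that surface.
\end{lemma}

\begin{proof}
Constants may now depend on everything except $j$ and the parameter in question. The form $q_1$ dominates the $H^1$ norm. Using the extension operator in case (III), we obtain (G5) from the min-max principle, and also $\|u\|_{L^s}^2\lesssim s\,q_1[u]$ on the surface for $s\ge2$. Taking $s=L$ gives
\begin{equation}\label{sob}
\fint_D|u|^2\lesssim L\,q_1[u]\qquad\text{if }|D|>j^{-41}.
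\end{equation}

\emph{The sets.} Let $U_0\subset U\cup S$ be a compact neighbourhood of $S$ and of the support of $\mathfrak k$. In case (III) let $\Gamma$ be the union of the circles $\gamma_{ab},\gamma'_{ab}$ and of the boundaries of the removed discs. In the other cases let $\Gamma=\varnothing$. The $w$-neighbourhood of $\Gamma$ has area $O(w)$, uniformly in $n$.

In each triangle of the fixed triangulation take a coordinate grid of mesh $j^{-20}$. Keep the squares $D$ that lie in the triangle, meet $U_0$, have not been removed, and satisfy
$$r_D:=\min(1,\dist(D,\Gamma))\ge j^{-10}.$$
They cover $U_0$ up to area $O(j^{-10})$, and $\sum_D|D|/r_D\lesssim L$. The Poincar\'e inequality gives (G3).

\emph{Conditions \textup{(G1)} and \textup{(G2)}.} Suppose we know that, for some $\varpi\ge1$,
\begin{equation}\label{band}
\fint_D|u|^2\le\varpi\,i\,\|u\|^2,\qquad u\in\ran\one_{[i^2,(i+1)^2)}(P),\quad i\ge1 .
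\end{equation}
Then $\fint_D|u|^2\lesssim\varpi L\,q_k[u]$ for all $u$ and $k$. For $k\ge j^{41}$ this is trivial. For smaller $k$, apply \eqref{sob} to the spectral parts below $1$ and above $4k^2$, where $q_1\lesssim q_k$. To the rest apply the Cauchy--Schwarz inequality and $\sum_{i<2k}i/(|i^2-k^2|+k)\lesssim L$. So it suffices to prove \eqref{band} with $\varpi\lesssim L/r_D$, and to take $\omega_D=CL^2/r_D$.

In case (I) let $P^0=-\Delta_N\oplus0+\Lambda(1-\mathsf E)$, and in case (II) let $P^0=-\Delta_N\oplus0$. By \eqref{weyl}, $P^0$ satisfies \eqref{band} with $\varpi=O(1)$. This is uniform in $\Lambda$, which only shifts the nonconstant modes of the sheets upwards. Hence $\fint_D|u|^2\lesssim L\,q^0_i[u]$, where $q_i^0$ is formed with $P^0$.

By \eqref{circ}, $P-P^0$ is the sum of a bounded operator and a nonnegative form that is $O(\|u\|\|u\|_{H^1})$. For $u$ as in \eqref{band}, both $u$ and $v=\operatorname{sgn}(P^0-i^2)u$ have $H^1$ norm $O(i\|u\|)$. Pairing $(P-i^2)u$ with $v$ gives $q_i^0[u]\lesssim i\|u\|^2$. This proves \eqref{band} with $\varpi\lesssim L$.

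In case (III), $\|(\Delta+i^2)u\|+\|\nabla u\|\lesssim i\|u\|$ on the surface. On a coordinate disc of radius $cr_D$ about a point of $D$, the density of the metric is comparable to $1$ and has gradient $O(1/r_D)$. If $cir_D\ge1$, Lemma~\ref{lem:point} gives $|u|^2\lesssim(i/r_D)\|u\|^2$ on $D$. Otherwise \eqref{sob} gives $\fint_D|u|^2\lesssim Li^2\|u\|^2\lesssim(Li/r_D)\|u\|^2$.

\emph{Condition \textup{(G4)}.} Let $\|(P-\lambda)u\|\le jL^{-2}\|u\|$. Choose $\chi\in C^\infty(M)$ vanishing near the support of $\mathfrak k$, with $1-\chi$ supported in the interior of $U_0$. The circles and necks eventually lie where $\chi=0$. By Caccioppoli's inequality,
$$\|(\Delta+\lambda)(\chi u)\|\lesssim jL^{-2}\|u\|+j\|u\|_{L^2(U_0)}.$$
If $M\neq\varnothing$, then \eqref{djn} on the fixed surface $M$ gives $\|\chi u\|\lesssim L^{-1}\|u\|+L\|u\|_{L^2(U_0)}$.

Next let $f$ be the indicator of a node; in case (I) and for $v\ne s$, take instead the indicator of $\widetilde S_v$. Then $\|Pf\|=O(1)$, so $|\langle u,f\rangle|\lesssim\|u\|/j$. This bounds the values at the nodes, and we conclude that $\|u\|\lesssim L\|u\|_{L^2(U_0)}$.

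The uncovered part of $U_0$ carries mass at most $Cj^{-5}\|u\|_{L^4}^2\lesssim j^{-3}\|u\|^2$. Together with (G3) this proves (G4).

For the last assertion, argue as in case (II) on the fixed surface. Take $\chi=1$, no circles, and a smaller closed disc as $U_0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:real}]
In each limit, Hypothesis~\ref{hyp:ports} persists for the existing ports on a range of levels whose upper end tends to infinity. Eventually this range extends beyond $j_*$. For all higher levels we take new ports from Lemmas~\ref{lem:unif} and~\ref{lem:sample}. After (III), we choose the ports of all sufficiently high levels inside a sheet.

A diagonal choice of $\Lambda,\eta,n$ thus gives $P_\nu\to P$, with ports that satisfy Hypothesis~\ref{hyp:ports} and at each fixed level eventually are the old ones. Only finitely many of them meet $M$. The same three limits with the nodes omitted converge to $F^\eps$, so we can also arrange (ii).

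By Lemma~\ref{lem:tail} and \eqref{bdd}, $A_\nu\to A$. At any fixed level we can therefore eventually keep the endpoints of the slots. Then \eqref{obs} persists there, and $\mathcal E_I,b_I,D_I,R_\Omega$ converge. We choose the isometries so that the hubs and the $\iota_t$ converge as well. At high levels \eqref{obs} holds uniformly in $\nu$ by Lemma~\ref{lem:obs}, so hubs can be built at every level.

Use the conductances left between the nodes, and the $Z_t$ with $t<\Theta$, as low parameters. By Lemma~\ref{lem:tail} and \eqref{bdd} the assumptions of Lemma~\ref{lem:stab} hold. This gives (i) and parts (b), (c) of Hypothesis~\ref{hyp:adm}. Part (d) consists of strict inequalities and persists.

Let $\Sigma_\nu\subset U$ be a small compact neighbourhood of the ports on $M$ and of the discs $|z|\le\sqrt\epsilon$ in $M$. Let $U_\nu$ be the complement in $M_\nu$ of the closure of $M\setminus\Sigma_\nu$. Since $\sum_{j\ge J}2jL^{10}j^{-19}=o(1/J)$ and $n\sqrt\epsilon\to0$, we obtain (iii) and part (a).
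\end{proof}

\section{Spectrum of the limit surface}\label{sec:limit}

We can now prove Theorem~\ref{th:main}. Write $R(\cdot)$ for the resolvent at $-1$ of a network, or of the Neumann Laplacian of a surface, extended by zero.

\subsection{The induction}

Start with a single node of mass one. At stage $n$ we have an admissible network with surface $M_n$ and open set $U_n$. Apply Proposition~\ref{prop:add} to add all unused terms up to $4^n$, and in any case at least one. Call the resulting finite part $F_n$. Then apply Proposition~\ref{prop:real} to obtain the next network, the surface $M_{n+1}$ and a compact set $\Sigma_n\subset U_n$. Put $O_n=M_n\setminus\Sigma_n$.

By (iii), $O_n$ is an open subset of $M_{n+1}$ disjoint from $U_{n+1}\supset\Sigma_{n+1}$. Hence $O_n\subset O_{n+1}$ isometrically, and
$$\mathcal M=\bigcup_nO_n$$
is a smooth oriented surface of negative curvature.

Let $\mathfrak H$ be the direct sum of the $L^2$ spaces of all sheets ever created, with their original metrics. The embeddings in (III) place all $L^2(M_n)$, $L^2(O_n)$ and $L^2(\mathcal M)$ consistently in $\mathfrak H$. Choose $s$ to be the lighter part of its division. Then at each stage at least a quarter of the mass of every node of the finite part is turned into sheets. So the sheets descending from a node have total area equal to its mass. Identifying the node with their union embeds $L^2(F_n)$ in $\mathfrak H$ as well.

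Fix an orthonormal basis on each sheet when it is created. At stage $n$, write $R\approx R'$ if the matrix elements of $R-R'$ are at most $2^{-n}$ between the first $n$ basis vectors of the sheets that make up $M_n$. We make the choices in the following order.

\begin{enumerate}
\item Take $J'$ large and the perturbation in Proposition~\ref{prop:add} at most $2^{-n}$ in resolvent norm. By Lemma~\ref{lem:tail} we can ensure that the levels $j\ge J'$ change the resolvent by at most $2^{-n}$. By (iii) and Lemma~\ref{lem:remove} we can ensure in advance that $R(O_n)\approx R(M_n)$.
\item Take $s$ so light and $\eps$ so small that $R(F_n^\eps)\approx R(F_n)$ with room to spare. This is possible because, as both tend to zero, $F_n^\eps$ tends to the network before the last division, and a division does not affect the resolvent on $L^2(M_n)$.
\item Take $\nu$ so large that the resolvents in (i) and the areas in (ii) differ by at most $2^{-n}$, and that $R(M_{n+1})\approx R(F_n)$.
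\end{enumerate}

Each level is included in the finite part exactly once, and its mass is $O(j^{-2}L^4)$. Hence $\mathcal M$ has finite area.

\subsection{The limit operator}

The terms added at stage $n+1$ exceed $4^n$. By (1) and (3) it follows that
$$\|R(F_{n+1})-R(F_n)\|\le C2^{-n}.$$
So $R(F_n)$ converges in norm to a compact operator $R_\infty$ on $\mathfrak H$. The full network containing $F_n$ has precisely the terms of \eqref{seq} as its eigenvalues up to $4^n$, and its resolvent is within $2^{-n}$ of $R(F_n)$. By the min-max principle, the nonzero eigenvalues of $R_\infty$ are exactly the numbers $(1+\lambda_l)^{-1}$, $l\ge0$, with multiplicities.

By (3) and (1), the operators $R(M_n)$ and $R(O_n)$ converge weakly to $R_\infty$. We claim that $R(O_n)$ also converges weakly to $R(\mathcal M)$. Restricting test functions from $\mathcal M$ to $O_n$ in \eqref{sup} gives $\liminf\langle R(O_n)f,f\rangle\ge\langle R(\mathcal M)f,f\rangle$. Conversely, the functions $R(O_n)f$ and their gradients, extended by zero, converge weakly along subsequences. Since every compact subset of $\mathcal M$ lies in some $O_n$, the limits are an element of $H^1(\mathcal M)$ and its gradient. Lower semicontinuity in \eqref{sup} gives the opposite inequality for the upper limit.

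Thus $R(\mathcal M)=R_\infty$. The Neumann Laplacian of $\mathcal M$ has compact resolvent, and its eigenvalues are the terms of \eqref{seq}. Since the area is finite and $0$ is simple, $\mathcal M$ is connected. Theorem~\ref{th:main} is proved. \qed

\appendix
\section{}\label{app}

We collect here the proofs of three facts of a standard type that were used above.

\subsection{The necessary condition}\label{app:nec}

\begin{proof}[Proof of Proposition~\ref{prop:nec}]
Embed a small ball of $\mathcal M$ isometrically in a closed manifold of the same dimension $d$. Let $\chi\not\equiv0$ be a smooth function supported in the ball, with $0\le\chi\le1$. Let $\mathcal E$ be spanned by the eigenfunctions of the closed manifold with frequencies in $[k,k+w]$.

If $w$ is a large constant, \eqref{weyl} shows that $\dim\mathcal E\le Ck^{d-1}$ and that the compression of $\chi^2$ to $\mathcal E$ has trace at least $ck^{d-1}$. So $\|\chi u\|\ge c'\|u\|$ on a subspace of dimension at least $c'k^{d-1}$. On this subspace $\|(\Delta+k^2)(\chi u)\|\le C'k\|\chi u\|$. By the spectral theorem, $\mathcal M$ has at least $c'k^{d-1}$ eigenvalues within $C'k$ of $k^2$. Adding a bounded number of disjoint intervals of this kind gives \eqref{nec}.
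\end{proof}

\subsection{A pointwise estimate}

The next lemma is a local version of the Morrey--Campanato estimates of \cite{PV99}. Norms are taken over the Euclidean disc $B_R\subset\R^2$.

\begin{lemma}\label{lem:point}
Let $k^{-1}\le R\le1$, $C_0^{-1}\le\rho\le C_0$ and $|\nabla\rho|\le C_0/R$. If $-\Delta u-k^2\rho u=f$ in $B_R$, then
$$|u(0)|^2\le\frac{C}{kR}\bigl(\|\nabla u\|^2+k^2\|u\|^2+\|f\|^2\bigr),$$
where $C$ depends only on $C_0$.
\end{lemma}

\begin{proof}
We may take $u$ real. Multiplying the equation by $x\cdot\nabla u$ and by $u$ gives
\begin{align*}
s\int_{\partial B_s}(u_r^2-u_\tau^2+k^2\rho u^2)&=\int_{B_s}k^2(2\rho+x\cdot\nabla\rho)u^2-2\int_{B_s}f\,x\cdot\nabla u,\\
\int_{B_s}|\nabla u|^2&=\int_{B_s}(k^2\rho u^2+fu)+\int_{\partial B_s}uu_r .
\end{align*}
Put $e(s)=\int_{B_s}(|\nabla u|^2+k^2\rho u^2)$ and $\sigma=s+C_1/k$, with $C_1$ a large constant. The two identities imply
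$$e\le\sigma e'+C\sigma e/R+C\sigma\|f\|e^{1/2}.$$
So $y=(e/\sigma)^{1/2}$ satisfies $y'\ge-Cy/R-C\sigma^{-1/2}\|f\|$. Integrating from $1/k$ to $R$ gives $k\,e(1/k)\le C(e(R)/R+R\|f\|^2)$. Finally, the interior elliptic estimate on $B_{1/k}$ gives $|u(0)|^2\le C(e(1/k)+k^{-2}\|f\|^2)$.
\end{proof}

\subsection{Removing small sets}

\begin{lemma}\label{lem:remove}
Let $M$ be a closed surface. Let $\Sigma_\nu\subset M$ be compact sets covered by balls whose radii have sums tending to zero. Then $R(M\setminus\Sigma_\nu)\to R(M)$ weakly.
\end{lemma}

\begin{proof}
Restricting test functions in \eqref{sup} gives one inequality for the quadratic forms. For the other, extend $u_\nu=R(M\setminus\Sigma_\nu)f$ and $\nabla u_\nu$ by zero, and pass to weak limits $u$ and $w$. In a coordinate square, the horizontal and vertical lines meeting $\Sigma_\nu$ fill a set whose area tends to zero. Integration by parts along the remaining lines shows that $w=\nabla u$. So $u\in H^1(M)$, and lower semicontinuity in \eqref{sup} finishes the proof.
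\end{proof}

\end{document}
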